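\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Hd}{\dot H^1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{abstract}
We classify the multi-bubble asymptotics of radial solutions to the focusing energy-critical Schr\"odinger equation in dimensions $n\ge7$. Suppose that, up to a free wave of any size, a solution stays close in $\Hd$ to a sum of $J$ ground states at separated scales. We show that it is global and that
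$$
u(t)=e^{i\theta_\infty}\sum_{j=1}^J(-i)^{j-1}W_{c_jt^{-\alpha_j}}+e^{it\Delta}u_++o_{\Hd}(1),\qquad \alpha_j=\tfrac12\big(\tfrac{n-2}{n-6}\big)^{j-1}-\tfrac12,
$$
where $c_1$ determines $c_2,\dots,c_J$. In particular, no finite number of concentrating ground states can form a radial singularity in finite time. Conversely, every choice of $J$, $c_1$, $\theta_\infty$ and radial $u_+\in\Hd$ is attained. The proof rests on an endpoint Strichartz estimate for a superposition of matrix potentials, each of which has a zero energy eigenvalue and a scale that changes with time.
\end{abstract}

\title[Threshold eigenvalues and bubble towers]{Threshold eigenvalues and the classification of bubble towers for the energy-critical Schr\"odinger equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns radial solutions $u(t)\in\Hd(\R^n)$, $n\ge7$, of
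\begin{equation}\label{NLS}
iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad p=\tfrac{n+2}{n-2}.
\end{equation}
The equation has the stationary solutions $e^{i\theta}W_\lambda$, called ground states or bubbles, where
$$
W(x)=\Big(1+\frac{|x|^2}{n(n-2)}\Big)^{-\frac{n-2}2},\qquad W_\lambda(x)=\lambda^{-\frac{n-2}2}W(x/\lambda).
$$
Its linearization at $W$ is built from the Schr\"odinger operators
$$
L_+=-\Delta-pV,\qquad L_-=-\Delta-V,\qquad V=W^{p-1}.
$$
With $\Lambda=\frac{n-2}2+x\cdot\nabla$, the symmetries of \eqref{NLS} give $L_+\Lambda W=L_-W=0$. Thus both operators have an eigenvalue at the threshold of the continuous spectrum.

For a scalar operator $H=-\Delta+U$ with rapidly decaying $U$, the effect of such an eigenvalue in dimensions $n\ge5$ was found by Jensen \cite{Jen} in weighted $L^2$, and by Goldberg and Green \cite{GGodd,GGeven} for maps from $L^1$ to $L^\infty$. If some zero energy eigenfunction has $\int U\psi\ne0$, the low energy part of $e^{itH}P_{ac}$ decays like $|t|^{2-\frac n2}$ instead of $|t|^{-\frac n2}$. For $L_\pm$ the corresponding integrals do not vanish:
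\begin{equation}\label{moments}
\int VW\,dx=\int W^p\,dx,\qquad \int pV\Lambda W\,dx=-\frac{n-2}2\int W^p\,dx.
\end{equation}
A principal reason for studying such linear estimates is to understand nonlinear waves near solitons. We show that the two numbers in \eqref{moments} dictate the long time behavior of any collection of concentric bubbles.

The soliton resolution conjecture predicts that a radial solution which is bounded in $\Hd$ splits, at the end of its lifespan, into a free wave and finitely many bubbles at separated scales. This is a theorem for the radial wave equation \cite{DKM,JL}, and it is open for \eqref{NLS} when $n\ge7$. The conjecture does not say which numbers of bubbles, scales and phases occur, or whether the lifespan can be finite. These are the questions we answer.

Scattering below the ground state was proved by Kenig--Merle \cite{KM} and Killip--Visan \cite{KV}. Solutions at the energy of $W$ were studied by Duyckaerts--Merle \cite{DM} and Li--Zhang \cite{LZ}. In three dimensions a single bubble can concentrate in infinite time \cite{OP} or in finite time \cite{Sch,Kim1}. The work closest to ours is that of Jendrej \cite{J}, who constructed a solution with two bubbles and no radiation for $n\ge7$; see \cite{JLX} for $n=6$. We know of no earlier solution of \eqref{NLS} with three or more concentric bubbles, and of no classification for two or more. For the radial energy-critical heat equation with $n\ge7$, towers of any height were constructed in \cite{dPMW} and classified by Kim and Merle \cite{KiM}. That equation dissipates energy, while \eqref{NLS} conserves it. Towers for equivariant Schr\"odinger maps were recently constructed in \cite{Yin}.

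To state the results, we measure the distance to $J$ separated bubbles by
$$
d_J(v)=\inf_{\lambda_j>0,\ \theta_j\in\R}\Big(\Big\|v-\sum_{j=1}^Je^{i\theta_j}W_{\lambda_j}\Big\|_{\Hd}+\sum_{j=2}^J\frac{\lambda_j}{\lambda_{j-1}}\Big).
$$
Put $c_*=\int W^p/\int W^2$. Given $c_1>0$, define $\ell_j(t)=c_jt^{-\alpha_j}$, where
$$
\alpha_j=\frac12\Big(\frac{n-2}{n-6}\Big)^{j-1}-\frac12,\qquad c_j=\Big(\frac{\alpha_j}{c_*}\Big)^{\frac2{n-6}}c_{j-1}^{\frac{n-2}{n-6}}\quad(j\ge2).
$$
Then $\ell_1=c_1$ and, with $\nu=\frac{n-6}2$,
\begin{equation}\label{model}
(\ell_j^{-\nu})'=\nu c_*\,\ell_{j-1}^{-\frac{n-2}2},\qquad j\ge2.
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\ge7$ and $J\ge1$. There is $\delta_0>0$ with the following property. Let $u$ be a radial solution of \eqref{NLS} with maximal forward time of existence $T\le\infty$. Suppose that for some radial $u^*\in\Hd$,
$$
\limsup_{t\to T}d_J\big(u(t)-e^{it\Delta}u^*\big)<\delta_0.
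$$
Then $T=\infty$, and there are $c_1>0$, $\theta_\infty\in\R$ and $u_+\in\Hd$ such that
\begin{equation}\label{asymp}
\lim_{t\to\infty}\Big\|u(t)-e^{i\theta_\infty}\sum_{j=1}^J(-i)^{j-1}W_{\ell_j(t)}-e^{it\Delta}u_+\Big\|_{\Hd}=0.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:exist}
Let $n\ge7$. For every $J\ge1$, $c_1>0$, $\theta_\infty\in\R$ and radial $u_+\in\Hd$ there is a radial solution of \eqref{NLS}, defined for all large $t$, which satisfies \eqref{asymp}.
\end{theorem}

When $T$ is finite, $e^{it\Delta}u^*$ converges in $\Hd$ as $t\to T$. Hence Theorem~\ref{thm:main} contains the following statement.

\begin{corollary}
Let $n\ge7$. There is no radial solution with a finite maximal time $T$ such that $d_J(u(t)-u^*)\to0$ as $t\to T$ for some $J\ge1$ and some radial $u^*\in\Hd$.
\end{corollary}

No smallness, decay or extra regularity is required of the radiation, and there is no spectral hypothesis. We do not prove the soliton resolution conjecture. The theorems list exactly the asymptotics of the radial solutions which obey it. If the conjecture is true, it follows that every bounded radial solution in dimension $n\ge7$ is global, and that it either scatters or satisfies \eqref{asymp}.

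The proof reduces \eqref{NLS} to a small perturbation of the system
\begin{equation}\label{ODE}
\frac{\lambda_j'}{\lambda_j}=\frac{c_*\zeta_j}{\lambda_j^2}\sin\vartheta_j,\qquad \theta_j'=\frac{n-2}2\,\frac{c_*\zeta_j}{\lambda_j^2}\cos\vartheta_j,
\end{equation}
where $\zeta_j=(\lambda_j/\lambda_{j-1})^{\frac{n-2}2}$, $\zeta_1=0$ and $\vartheta_j=\theta_j-\theta_{j-1}$. Its coefficients come from \eqref{moments}. For $J=2$ this is the system behind \cite{J}. The difficulty is that a general solution carries radiation which is far larger than $\zeta_j$ and has no rate of decay.

There are three steps. First, we move the zero and unstable eigenvalues into the stable half-plane by a finite rank modification, and prove an $L^2$ in time bound for the radiation in the presence of all $J$ potentials. The treatment of slowly varying parameters as a perturbation follows an idea of Beceanu \cite{Bec}. Second, we show that the radiation displaces the parameters by a small amount, although its effect on their derivatives is only known to be square integrable. This uses a normal form like that of Gustafson, Nakanishi and Tsai \cite{GNT} for one harmonic map, together with a summation over scales in the manner of Young integration. Third, a monotone quantity for \eqref{ODE} bounds the total interaction between the bubbles, which is the source term in the first step.

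Section~\ref{sec:res} treats the resolvent for one bubble, and Section~\ref{sec:str} proves the Strichartz estimate for a tower. Section~\ref{sec:mod} applies it to \eqref{NLS}. In Section~\ref{sec:dyn} we derive \eqref{ODE} and prove both theorems. The spectral facts and the spatial integral estimates used along the way are proved in Section~\ref{sec:spec}.

\section{Resolvent estimates}\label{sec:res}

From now on $n\ge7$, so that $1<p<2$, and all functions of $x$ are radial. Implicit constants may depend on $n$ and $J$. We write $\la g,h\ra=\re\int g\bar h$ and take adjoints with respect to this real pairing. Let $2^*=\frac{2n}{n-2}$ and $2_*=\frac{2n}{n+2}$. Let $X$ and $Y$ be the completions of $C_c^\infty$ in the Lorentz norms
$$
\|h\|_X=\|\nabla h\|_{L^{2^*,2}},\qquad \|F\|_Y=\|\nabla F\|_{L^{2_*,2}}.
$$
The Sobolev and H\"older inequalities in Lorentz spaces give
\begin{equation}\label{hardy}
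\|h\|_{L^{\frac{2n}{n-4},2}}+\big\||x|^{-1}h\big\|_{L^{2^*,2}}+\big\||x|^{-2}h\big\|_2\les\|h\|_X,\qquad \|F\|_2\les\|F\|_Y.
\end{equation}
On an interval with left endpoint $t_0$ put $KF(t)=\int_{t_0}^te^{i(t-t')\Delta}F(t')\,dt'$. We use the endpoint Strichartz estimate \cite[Theorem 10.1]{KT},
\begin{equation}\label{str}
\|e^{it\Delta}h+KF\|_{L^\infty\Hd\cap L^2X}\les\|h\|_{\Hd}+\|F\|_{L^2Y},
\end{equation}
and its inhomogeneous extension \cite{Fos,Vil}: for all sufficiently small $|\gamma|$,
\begin{equation}\label{foschi}
\|KF\|_{L^2L^{\tilde q}}\les\|F\|_{L^2L^q},\qquad \tfrac1q=\tfrac1{2_*}+\tfrac\gamma n,\quad \tfrac1{\tilde q}=\tfrac1{2^*}+\tfrac\gamma n.
\end{equation}
We also use the local theory of \eqref{NLS}, see \cite[Section 1]{KV}. Solutions lie in $C\Hd$ and depend continuously on their data on compact time intervals. They extend past any finite time up to which their $L^{2(n+2)/(n-2)}_{t,x}$ norm is finite. By the Strichartz estimates they lie in $L^2_{loc}X$. By interpolation, $L^\infty\Hd\cap L^2X\subset L^{2(n+2)/(n-2)}_{t,x}$.

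For $h=h_1+ih_2$ write $Lh=L_+h_1+iL_-h_2$. The linearized generator is
$$
\cA h=i\Delta h+if'(W)h=-iLh,\qquad f'(W)h=V(ph_1+ih_2).
$$
Set
$$
e_1=-\Lambda W,\quad e_2=iW,\qquad \psi_1=\|W\|_2^{-2}W,\quad \psi_2=-i\|W\|_2^{-2}\Lambda W.
$$
Then $\cA e_l=\cA^*\psi_l=0$. Since $\la\Lambda W,W\ra=-\|W\|_2^2$, we have $\la e_k,\psi_l\ra=\delta_{kl}$.

By \cite[Lemma 5.1]{DM} and \cite[Section 2]{LZ}, there are $\kappa>0$ and a Schwartz function $e_3=y_1+iy_2\neq0$ with $\cA e_3=\kappa e_3$. We have $\kappa\la y_1,y_2\ra=\la L_-y_2,y_2\ra>0$. Hence a real multiple $\varphi_3$ of $i\bar e_3$ satisfies $\la e_3,\varphi_3\ra=1$ and $\cA^*\varphi_3=\kappa\varphi_3$. Choose $\varphi_1,\varphi_2\in C_c^\infty$, with $\varphi_1$ real and $\varphi_2$ imaginary, so that $\la e_k,\varphi_l\ra=\delta_{kl}$ for $1\le k,l\le3$. Define the modified potential
\begin{equation}\label{Vdef}
\cV h=if'(W)h-\sum_{l=1}^2\la h,\cA^*\varphi_l+\varphi_l\ra e_l-2\kappa\la h,\varphi_3\ra e_3.
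\end{equation}
The functions $e_1,e_2,e_3\in X\cap Y$ are eigenfunctions of $i\Delta+\cV$, with eigenvalues $-1,-1,-\kappa$.

We factor $\cV=BA$ through the Hilbert space $\cH=\Hd\times\R^3$. The components of $Ah$ are $V^{1/2}h$ and the three pairings in \eqref{Vdef}, and $B$ supplies the other factor $V^{1/2}$ and the functions $e_l$. Since $V^{1/2}\in L^n$ and $\nabla V^{1/2}\in L^{n/2}$, the maps $A:X\to\cH$ and $B:\cH\to Y$ are bounded. They are norm limits of operators $A^\circ,B^\circ$ of the same form in which all the coefficient functions lie in $C_c^\infty$. For such approximants, with constants depending on them,
\begin{equation}\label{nice}
\|A^\circ h\|_\cH\les\|\nabla h\|_{\tilde q}\quad(2\le\tilde q<n),\qquad \|\nabla B^\circ\phi\|_q\les\|\phi\|_\cH\quad(1\le q\le2).
\end{equation}
For $\sigma=(\lambda,\theta)$ let $S_\sigma h=e^{i\theta}\lambda^{-\frac{n-2}2}h(\cdot/\lambda)$. Apply unitarity and the $L^{\frac{2n}{n+4}}\to L^{\frac{2n}{n-4}}$ dispersive estimate to the gradient. As $\frac{2n}{n-4}<n$, \eqref{nice} yields
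\begin{equation}\label{kernel}
\|A^\circ S_\sigma^{-1}e^{it\Delta}S_{\sigma'}B^\circ\|_{\cH\to\cH}\les\min\big(1,(\lambda\lambda'/t)^2\big).
\end{equation}

To speak of the spectrum, we identify $h$ with $(h_1,h_2)$ and multiplication by $i$ with the rotation matrix $\cJ$, and then complexify. Let $R(z)=(z-\cJ\Delta)^{-1}$ for $\re z>0$. Applying \eqref{str} to $e^{zt}F$ on $(-\infty,0]$ shows that $R(z):Y\to X$ is uniformly bounded. By density, $R(z)F$ has a weak limit in $X$ at every point of the imaginary axis, and we keep the same notation for it.

\begin{lemma}\label{lem:inj}
If $\re z\ge0$, $h\in X$ and $h=R(z)\cV h$, then $h=0$.
\end{lemma}

\begin{proof}
Let $\cZ$ be the complex span of $e_1,e_2,e_3$. We have $(\cJ\Delta+\cV)h=zh$, and so $(z-\cA)h\in\cZ$. It suffices to show that $h\in\cZ$, since $\cJ\Delta+\cV$ has negative eigenvalues there.

If $\re z>0$, then $h\in H^2$ because $\cV h\in L^2$. Were $h\notin\cZ$, the $\cA$-invariant space $\cZ+\mathbb Ch$ would have a two dimensional part with spectrum in the right half-plane. This contradicts Lemma~\ref{lem:index}.

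Let $z=i\tau$ with $\tau\ne0$. By conjugation we may take $\tau>0$. Choose $e\in\cZ$ with $(z-\cA)e=(z-\cA)h$. Since $e,\Delta e\in Y$, we have $e=R(z)(z-\cJ\Delta)e$. Therefore $\tilde h=h-e$ solves $\tilde h=R(z)\cJ f'(W)\tilde h$. In terms of $h_\pm=\tilde h_1\pm i\tilde h_2$ this reads
$$
h_+=(-\Delta+\tau)^{-1}F_+,\quad h_-=(-\Delta-\tau+i0)^{-1}F_-,\quad F_\pm=V\big(\tfrac{p+1}2h_\pm+\tfrac{p-1}2h_\mp\big).
$$
By \eqref{hardy}, $\la x\ra^2F_\pm\in L^2$. Both $\int h_+\bar F_++\int h_-\bar F_-$ and $\int h_+\bar F_+$ are real. Thus $\im\int h_-\bar F_-=0$, which means that $\widehat F_-$ vanishes on the sphere of radius $\sqrt\tau$. Agmon's division theorem \cite[Theorem 3.2]{Ag} then gives $\la x\ra h_-\in L^2$. Hence $\tilde h\in H^2$, and $\tilde h=0$ by Lemma~\ref{lem:emb}.

If $z=0$, pair $\cA h\in\cZ$ with $\psi_1$ and $\psi_2$. Integration by parts is allowed, since by \eqref{hardy} a cut-off at radius $R$ produces an error $O(R^{\frac{4-n}2})$. We find $\cA h=c\kappa e_3$ for some $c$. Then $\tilde h=h-ce_3$ satisfies $-\Delta\tilde h=f'(W)\tilde h\in L^{2_*}$. So $\tilde h\in\Hd$, and $\tilde h\in\cZ$ by Lemma~\ref{lem:index}.
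\end{proof}

\begin{prop}\label{prop:static}
The operator $1-AKB$ is invertible on $L^2(I;\cH)$, uniformly in the interval $I$.
\end{prop}

\begin{proof}
The Laplace transform turns this operator into multiplication by $M(z)=1-AR(z)B$. On $\re z\ge0$, the function $AR(z)B$ is a uniform limit of the functions $\int_0^\infty e^{-zt}A^\circ e^{t\cJ\Delta}B^\circ\,dt$. For $t>0$ the free kernel is smooth, so these integrands are compact and norm continuous in $t$. They are integrable by \eqref{kernel}. Thus $M(z)-1$ is compact, is continuous on the closed half-plane, and tends to zero at infinity.

If $M(z)\phi=0$, then $h=R(z)B\phi$ satisfies $Ah=\phi$ and $h=R(z)\cV h$, so $\phi=0$ by Lemma~\ref{lem:inj}. By the Fredholm alternative, $M(z)^{-1}$ is bounded on $\re z\ge0$ and analytic in the interior. The Paley--Wiener theorem gives a bounded causal inverse on a half-line, and this restricts to every initial segment.
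\end{proof}

\section{Strichartz estimates for a tower of potentials}\label{sec:str}

Let $\sigma_j=(\lambda_j,\theta_j)$, $1\le j\le J$, be $C^1$ paths on a compact interval $I$, and write $S_j=S_{\sigma_j(t)}$. Each path has its own time $s_j$, speed $a_j$ and potential $\cV_j$:
$$
ds_j=\lambda_j^{-2}dt,\qquad a_j=(a_{j1},a_{j2})=\frac d{ds_j}(\log\lambda_j,\theta_j),\qquad \cV_j=\lambda_j^{-2}S_j\cV S_j^{-1}.
$$
The next estimate puts no limit on the total change of any scale.

\begin{prop}\label{prop:tower}
There is $\eta>0$ such that the following holds uniformly in $I$. Assume that $\lambda_j\le\eta\lambda_{j-1}$ on $I$ for $j\ge2$, and that $\int_I|a_j|^2ds_j\le\eta^2$ for all $j$. If $g,g_0\in L^2(I;X)$ and $g=g_0+K\sum_j\cV_jg$, then $\|g\|_{L^2X}\les\|g_0\|_{L^2X}$.
\end{prop}

\begin{proof}
Put $A_j=\lambda_j^{-1}AS_j^{-1}$ and $B_j=\lambda_j^{-1}S_jB$. These have the same norms as $A$ and $B$, and $\cV_j=B_jA_j$. We have
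$$
A_jg=A_jg_0+\sum_kA_jKB_k(A_kg).
$$
By \eqref{str} it suffices to invert this system on $L^2(I;\cH)^J$. The map $\phi\mapsto\lambda_j\phi$ is unitary from $L^2(dt)$ to $L^2(ds_j)$. We claim that, as $\eta\to0$, it turns $A_jKB_j$ into $AKB+o(1)$, and that $A_jKB_k=o(1)$ for $j\ne k$. Proposition~\ref{prop:static} then completes the proof. By \eqref{str} we may prove the claim with fixed approximants $A^\circ,B^\circ$ in place of $A,B$.

Let $j_0=\min(j,k)$ and fix a large $N$. Divide $I$ into consecutive intervals of $s_{j_0}$-length $N$, the last possibly shorter. On two adjacent intervals, $\log\lambda_{j_0}$ and $\theta_{j_0}$ vary by $O(\eta N^{1/2})$, which we take to be small.

If $t,t'$ lie in intervals that are neither equal nor adjacent, then $|t-t'|\gtrsim N\max(\lambda_j(t),\lambda_k(t'))^2$. By \eqref{kernel}, the kernel of $A_j^\circ KB_k^\circ$ there is $O(\lambda_j(t)\lambda_k(t')|t-t'|^{-2})$. Schur's test with the weights $1/\lambda_j$ and $1/\lambda_k$ bounds this part by $O(1/N)$. The same holds for the corresponding part of $A^\circ KB^\circ$.

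The remaining part is a sum of boundedly overlapping blocks, each supported on at most two adjacent intervals. Suppose first that $j\ne k$. With the exponents of \eqref{foschi}, scaling \eqref{nice} gives
$$
\|A_j^\circ h\|_\cH\les\lambda_j^{-\gamma}\|\nabla h\|_{\tilde q},\qquad \|\nabla B_k^\circ\phi\|_q\les\lambda_k^\gamma\|\phi\|_\cH.
$$
Take $\gamma$ small, with the sign of $k-j$. The larger scale is essentially constant on a block, so \eqref{foschi} bounds each block by $O(\eta^{|\gamma|})$.

If $j=k$, the kernel in the variable $s=s_j$ is
$$
A^\circ S_j(s)^{-1}S_j(s')\,e^{i(t-t')\lambda_j(s')^{-2}\Delta}B^\circ,\qquad 0<s-s'\le2N.
$$
It is bounded. As $\eta\to0$, the parameters of $S_j(s)^{-1}S_j(s')$ tend to $(1,0)$, and $(t-t')\lambda_j(s')^{-2}\to s-s'$. Because the free kernel is smooth for positive times, this operator converges in norm to $A^\circ e^{i(s-s')\Delta}B^\circ$, uniformly on $1/N\le s-s'\le2N$. The range $s-s'<1/N$ contributes $O(1/N)$. The claim follows on letting $\eta\to0$ and then $N\to\infty$.
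\end{proof}

\section{The modulated equation}\label{sec:mod}

Let $u$ solve \eqref{NLS} on an interval $I$ containing its left endpoint. Let $r=e^{it\Delta}r_0$ with $r_0$ Schwartz, put $v=u-r$, and assume that
\begin{equation}\label{tube}
d_J(v(t))\le\delta\qquad(t\in I)
\end{equation}
with $\delta$ small. Unless stated otherwise, $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in $u$, $r_0$ and $I$.

The function $v$ solves $v_t=i\Delta v+if(v)+\fe$, where $\fe=i(f(v+r)-f(v))$. We have $|\nabla\fe|\les|r|^{p-1}|\nabla v|+|u|^{p-1}|\nabla r|$. H\"older's inequality and the free decay of $r$ therefore give
\begin{equation}\label{forcing}
\|\fe(t)\|_{\Hd}+\|\fe(t)\|_Y^2\le C(r_0)\la t\ra^{-2}.
\end{equation}

The standard modulation argument (cf. \cite{J,JL}) gives $C^1$ paths $\sigma_j(t)$ such that
\begin{equation}\label{decomp}
v=\sum_{j=1}^JQ_j+g,\quad Q_j=S_jW,\qquad w_j:=S_j^{-1}g,\quad \la w_j,\varphi_1\ra=\la w_j,\varphi_2\ra=0.
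\end{equation}
Indeed, the Jacobian of these $2J$ conditions in the variables $(\log\lambda_j,\theta_j)$ is $-1+o(1)$. The parameters depend continuously on $v$. Moreover $\|g\|_{\Hd}\les\delta$ and $\mu_j:=\lambda_j/\lambda_{j-1}\les\delta$. Recall that $\zeta_j=\mu_j^{(n-2)/2}$ and $\vartheta_j=\theta_j-\theta_{j-1}$, and set $\zeta_1=\zeta_{J+1}=0$. Define
\begin{gather*}
\rho=\|g\|_X,\qquad D=\sum_{j=2}^J\frac{\zeta_j}{\lambda_{j-1}^2},\qquad \Theta=\rho^2+D+\|\fe\|_Y^2+\|\fe\|_{\Hd},\\
\xi_j=\lambda_j\Theta^{1/2},\qquad m(I)=\int_I\Theta\,dt=\int_I\xi_j^2\,ds_j.
\end{gather*}
The quantity $m$ is scale invariant. Since $\zeta_j\le\mu_j^2$, we have
\begin{equation}\label{zetaxi}
\zeta_j\le\xi_j,\qquad \zeta_{j+1}\le\xi_j^2.
\end{equation}
The remainder solves $g_t=i\Delta g+G$, where
$$
G=\sum_k\big(if'(Q_k)g-\partial_tQ_k\big)+i\cN+\fe,\qquad \cN=f(v)-\sum_k\big(f(Q_k)+f'(Q_k)g\big).
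$$
Let $\Lambda_1=-\Lambda$ and $\Lambda_2=i$. In the frame of the $j$-th bubble the equation becomes
\begin{gather}
\partial_{s_j}w_j=\cA w_j-\sum_{l=1}^2a_{jl}(e_l+\Lambda_lw_j)+\fr_j,\label{weq}\\
\fr_j=\lambda_j^2S_j^{-1}\Big[\sum_{k\ne j}\big(if'(Q_k)g-\partial_tQ_k\big)+i\cN+\fe\Big].\nonumber
\end{gather}

\begin{lemma}\label{lem:N}
We have $\|\cN\|_Y\les o(1)\rho+D^{1/2}$.
\end{lemma}

The proof is in Section~\ref{sec:spec}. We write $E=o(1)\rho+D^{1/2}+\|\fe\|_Y$ for the size of the error terms, and $b_j=\la w_j,\varphi_3\ra$ for the unstable coordinates.

\begin{lemma}\label{lem:mod}
We have $|a_j|+\|\fr_j\|_2+\||x|^{-2}w_j\|_2\les\xi_j$ and $\|G\|_Y\les\Theta^{1/2}$. Moreover,
\begin{equation}\label{ab}
a_{jl}=\la w_j,\cA^*\varphi_l\ra+O(\lambda_jE),\qquad \partial_{s_j}b_j=\kappa b_j+O(\lambda_jE).
\end{equation}
\end{lemma}

\begin{proof}
Note that $\|\lambda_j^2S_j^{-1}F\|_2=\lambda_j\|F\|_2$ and $\||x|^{-2}w_j\|_2\les\lambda_j\rho$. Also $\|\partial_tQ_k\|_Y\les|a_k|/\lambda_k$ and $\|f'(Q_k)g\|_Y\les\rho$.

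Let $\varphi$ be a Schwartz function and $k\ne j$. By dominated convergence, $\big\||x|^2|S_j^{-1}Q_k|^{p-1}\varphi\big\|_2=o(1)$. In addition, $L^2$-normalized dilates of fixed functions at separated scales have inner product $o(1)$. Together with Lemma~\ref{lem:N}, this gives
$$
\lambda_j^{-1}|\la\fr_j,\varphi\ra|\les E+o(1)\sum_k|a_k|/\lambda_k.
$$
Pairing \eqref{weq} with $\varphi_1,\varphi_2$ yields $a_{jl}=\la w_j,\cA^*\varphi_l\ra+O(\delta|a_j|)+\la\fr_j,\varphi_l\ra$. Divide by $\lambda_j$ and sum, to get $\sum_k|a_k|/\lambda_k\les\rho+E$. All the assertions follow, the last one on pairing \eqref{weq} with $\varphi_3$.
\end{proof}

\begin{prop}\label{prop:rho}
If $I=[t_0,t_1]$ and $m(I)\le\delta$, then
$$
\|\rho\|_{L^2(I)}\les\|e^{i(t-t_0)\Delta}g(t_0)\|_{L^2(I;X)}+\sum_j|b_j(t_1)|+\|D\|_{L^1(I)}^{1/2}+\|\fe\|_{L^2(I;Y)}.
$$
\end{prop}

\begin{proof}
By \eqref{Vdef}, \eqref{decomp} and \eqref{ab},
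$$
\Big\|G-\sum_j\cV_jg\Big\|_Y\les E+\sum_j|b_j|/\lambda_j.
$$
Solving the equation for $b_j$ backward from $t_1$ gives
$$
\int_Ib_j^2\lambda_j^{-2}\,dt=\int_Ib_j^2\,ds_j\les b_j(t_1)^2+\int_IE^2\,dt.
$$
Proposition~\ref{prop:tower} applies because $\int|a_j|^2ds_j\les m(I)$. Combine it with \eqref{str} and absorb the term $o(1)\|\rho\|_{L^2}$.
\end{proof}

The size of the interaction is not enough to determine the motion of the bubbles. We also need its leading term, tested against functions that decay only as fast as the zero energy eigenfunctions. The following lemma is proved in Section~\ref{sec:spec}.

\begin{lemma}\label{lem:int}
If $|\varphi|\les W$, then
$$
\la\fr_j,\varphi\ra=\zeta_j\big\la V(\sin\vartheta_j+ip\cos\vartheta_j),\varphi\big\ra+o(1)\zeta_j+O(\xi_j^2),
$$
where $o(1)$ tends to zero with $\max_k\mu_k$.
\end{lemma}

\section{Dynamics of the bubbles: the leading terms}\label{sec:dyn}

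\subsection{The reduced system}

We remain in the setting of Section~\ref{sec:mod}. Define $\tau_j$ by $\tau_j'=c_*\zeta_j/\lambda_j^2$, where the prime is $d/dt$. In particular $\tau_1'=0$.

\begin{prop}\label{prop:ode}
Assume $m(I)\le\delta$. There are locally Lipschitz functions $\tilde\lambda_j=(1+o(1))\lambda_j$ and $\tilde\theta_j=\theta_j+o(1)$ on $I$ such that, almost everywhere,
\begin{equation}\label{reduced}
(\log\tilde\lambda_j)'=\big(\sin\vartheta_j+o(1)\big)\tau_j',\qquad \tilde\theta_j'=\big(\tfrac{n-2}2\cos\vartheta_j+o(1)\big)\tau_j'.
\end{equation}
Here $o(1)$ tends to zero with $m(I)+\sup_I\max_k\mu_k$.
\end{prop}

\begin{proof}
Fix $j$ and drop it from the notation. A dot denotes $d/ds$, and lengths of intervals are measured in $s$. Put $\Phi=c_*\zeta\,(\sin\vartheta,\frac{n-2}2\cos\vartheta)$. By \eqref{moments}, this is the leading term of Lemma~\ref{lem:int} for the pair $\psi=(\psi_1,\psi_2)$. The main point is the estimate
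\begin{equation}\label{key}
\Big|\int_{I'}(a-\Phi)\,ds\Big|\les m(I')^{1/2}+o(1)\int_{I'}\zeta\,ds
\end{equation}
for every compact interval $I'\subset I$ on which $\max\lambda\le4\min\lambda$.

\emph{Step 1: dyadic pieces.} For dyadic $R\ge1$, let $\mathcal S_R$ consist of the smooth $\varphi$ with $|\partial^\beta\varphi|\les_\beta R^{2-n-|\beta|}$ that are supported in $\{R/2\le|x|\le2R\}$, or in $\{|x|\le2\}$ if $R=1$. Since $n\ge7$, they satisfy $\||x|^2\varphi\|_2\les R^{1/2}$ and $\|\varphi\|_2\les R^{-3/2}$. For $Z_\varphi=\la w,\varphi\ra$, Lemma~\ref{lem:mod} and \eqref{weq} give
\begin{equation}\label{Z1}
|Z_\varphi|\les R^{1/2}\xi,\qquad |\dot Z_\varphi|\les R^{-3/2}\xi+R^{1/2}\xi^2.
\end{equation}
If $H\subset I'$ is an interval with $|H|\ge R^2$, we also have
\begin{equation}\label{Z2}
\sup_H|Z_\varphi|\les R^{-1/2}m(H)^{1/2}.
\end{equation}
To see this, fix a time in $H$ and use the symmetries to arrange $\sigma=(1,0)$ at that time. The function $y(t)=\la g(t),\varphi\ra$ satisfies $|y|\les R^{1/2}\Theta^{1/2}$. From $g_t=i\Delta g+G$ we get $|y'|\les R^{-3/2}\Theta^{1/2}$. The chosen time lies in a subinterval of $H$ of $t$-length $R^2/16$. There $\sup|y|\les R^{-1}\|y\|_{L^2}+R\|y'\|_{L^2}$, which is \eqref{Z2}.

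\emph{Step 2: the normal form.} Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is smooth, equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$. Put $Z_R=\la w,\chi_R\psi\ra\in\R^2$. The components of $\chi_R\psi$ and of $\Lambda_l^*(\chi_R\psi)$ are sums of one element of $\mathcal S_{R'}$ for each dyadic $R'\le R$. Hence $|Z_R|\les R^{1/2}\xi$, and $\sup_H|Z_R|\les m(H)^{1/2}$ when $|H|\ge R^2$.

Since $\cA^*\psi=0$, the function $\cA^*(\chi_R\psi)$ is $O(R^{-n})$ and is supported where $|x|\sim R$. Also $\la e_k,\chi_R\psi_l\ra=\delta_{kl}+O(R^{4-n})$. By Lemma~\ref{lem:int}, $\la\fr,\chi_R\psi\ra=\Phi+O(R^{-2}\zeta+\xi^2)+o(1)\zeta$. Thus \eqref{weq} and \eqref{zetaxi} give
\begin{equation}\label{NF}
a-\Phi=-\dot Z_R-\sum_la_l\la w,\Lambda_l^*(\chi_R\psi)\ra+O(R^{-3/2}\xi+\xi^2)+o(1)\zeta.
\end{equation}
In particular,
\begin{equation}\label{crude}
a=-\dot Z_R+O(R^{-3/2}\xi+R^{1/2}\xi^2+\zeta).
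\end{equation}

\emph{Step 3: one interval.} Let $H\subset I'$ and $m=m(H)$, and suppose that $|H|\ge1$ and $|H|m^2\le1$. For $\varphi\in\mathcal S_R$ with $R^2\le|H|$, insert \eqref{crude}, with the same $R$, into $\int_HaZ_\varphi\,ds$. Integrate the term $\dot Z_RZ_\varphi$ by parts. By Steps 1 and 2, the boundary terms are $O(R^{-1/2}m)$, and $\int_H|Z_R\dot Z_\varphi|\,ds\les R^{-1}m+R^{1/2}m^{3/2}$. The error terms in \eqref{crude} are estimated by \eqref{Z1} and \eqref{Z2}. Altogether,
$$
\Big|\int_HaZ_\varphi\,ds\Big|\les R^{-1/2}m+R^{1/2}m^{3/2}+R^{-1/2}m^{1/2}\int_H\zeta\,ds.
$$
The sum of these bounds over dyadic $R\le|H|^{1/2}\le1/m$ is $O(m+m^{1/2}\int_H\zeta\,ds)$. Let $R_H$ be the largest such $R$. Integrating \eqref{NF} with $R=R_H$, we get
\begin{equation}\label{oneH}
\int_H(a-\Phi)\,ds=-Z_{R_H}\Big|_{\partial H}+O\big(m+|H|^{-1/4}m^{1/2}\big)+o(1)\int_H\zeta\,ds.
\end{equation}

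\emph{Step 4: summation.} Divide $I'$ from left to right into intervals $H_k$ with $|H_k|m_k^2=1$, where $m_k=m(H_k)$, and one last interval $H$ with $|H|m(H)^2\le1$. There are finitely many, since $|H_k|\ge1$. The last interval satisfies \eqref{key}, by \eqref{oneH} if $|H|\ge1$ and by the Cauchy--Schwarz inequality otherwise.

On $H_k$ the $O$-term in \eqref{oneH} is $O(m_k)$, and $R_{H_k}\sim1/m_k$. At the common endpoint of $H_k$ and $H_{k+1}$, apply \eqref{Z2} on the longer interval to the dyadic pieces between the two radii. This gives
$$
|Z_{R_{H_k}}-Z_{R_{H_{k+1}}}|\les(m_km_{k+1})^{1/2}\le m_k+m_{k+1}.
$$
The two outermost boundary terms are $O(m(I')^{1/2})$. Summing over $k$ proves \eqref{key}.

\emph{Step 5: the corrected parameters.} Consider an interval on which $\tau$ increases by at most $1$. As long as \eqref{key} applies, $\log\lambda$ oscillates by at most $1+o(1)<\log4$. By continuity, \eqref{key} applies on the whole interval. So $P=(\log\lambda,\theta)-\int\Phi\,ds$ has oscillation $o(1)$ there.

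Divide $I$ into intervals on which $\tau$ increases by exactly $1$, and possibly a last one on which it increases by at most $1$. Let $\tilde P$ agree with $P$ at the division points, be affine in $\tau$ between them, and be constant on the last interval. Then $\tilde P=P+o(1)$ and $\tilde P'=o(1)\tau'$. Define $(\log\tilde\lambda,\tilde\theta)=\tilde P+\int\Phi\,ds$.
\end{proof}

\begin{lemma}\label{lem:mono}
If $m(I)\le\delta$, then $\int_ID\,dt\les\sup_I\max_j\mu_j^2$. Moreover, $\tilde\mu_j=\tilde\lambda_j/\tilde\lambda_{j-1}$ satisfies $|(\tilde\mu_j^2)'|\les D$.
\end{lemma}

\begin{proof}
By definition $\sum_{j\ge2}\mu_j^2\tau_j'=c_*D$. We claim that $\mu_j^2\tau_{j-1}'=o(1)D$. This is trivial for $j=2$. Let $j\ge3$ and $\eta>0$. Where $\mu_j\le\eta\mu_{j-1}$, the left side is at most $\eta^2c_*D$. Elsewhere $\zeta_{j-1}\le\eta^{-\frac{n-2}2}\zeta_j$, so it is at most $\eta^{-\frac{n-2}2}\mu_j^2c_*D$. This proves the claim, and with it the bound for $(\tilde\mu_j^2)'$. Now \eqref{reduced} gives
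$$
\Big(\sum_{j\ge2}\tilde\mu_j^2\sin(\tilde\theta_j-\tilde\theta_{j-1})\Big)'=\sum_{j\ge2}\Big(2\sin^2\vartheta_j+\frac{n-2}2\cos^2\vartheta_j\Big)\mu_j^2\tau_j'+o(1)D\ge c_*D.
$$
Integrate over $I$.
\end{proof}

\begin{corollary}\label{cor:apriori}
If \eqref{tube} holds and $\int_I(\|\fe\|_{\Hd}+\|\fe\|_Y^2)\,dt\le\delta^2$, then $m(I)\les\delta^2$.
\end{corollary}

\begin{proof}
On a compact initial segment of $I$ with $m\le\delta$, Lemma~\ref{lem:mono} and Proposition~\ref{prop:rho} give $m\les\delta^2$. The result follows by continuity.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a Schwartz function $r_0$ with $\|u^*-r_0\|_{\Hd}<\delta_0$. By \eqref{forcing}, the hypotheses of Corollary~\ref{cor:apriori} hold on some $I=[t_0,T)$ with $\delta=2\delta_0$. Hence $m(I)\les\delta^2$, and Proposition~\ref{prop:ode} applies. It shows that $\tilde\lambda_1$ is constant and that
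\begin{equation}\label{scale}
(\tilde\lambda_j^{-\nu})'=-\nu c_*\big(\sin\vartheta_j+o(1)\big)\lambda_{j-1}^{-\frac{n-2}2},\qquad j\ge2.
\end{equation}
Suppose $T<\infty$. By \eqref{scale} and induction on $j$, every $\lambda_j$ is bounded below on $I$. As $g\in L^\infty\Hd\cap L^2X$, we get $u\in L_{t,x}^{2(n+2)/(n-2)}(I\times\R^n)$. This contradicts the maximality of $T$, so $T=\infty$.

Since $G\in L^2(I;Y)$, the function $e^{-it\Delta}g(t)$ converges in $\Hd$. Hence $u=\sum Q_j+e^{it\Delta}u_++o_{\Hd}(1)$ for some $u_+$. It remains to find the asymptotics of the parameters.

By Lemma~\ref{lem:mono}, each $\tilde\mu_j$ has a limit. The limit is zero, because $D$ is integrable and the scales are bounded above. So $\mu_j\to0$ and $\lambda_j\to0$ for $j\ge2$, and \eqref{reduced} forces $\tau_j\to\infty$.

Given $\eta>0$, we may now apply Proposition~\ref{prop:ode} on $[t_1,\infty)$, with $t_1$ so large that every $o(1)$ in it is at most $\eta$. For $j=1$ this shows that $(\lambda_1,\theta_1)$ converges, say to $(c_1,\theta_\infty)$ with $c_1>0$. Put $\theta_j^\infty=\theta_\infty-(j-1)\frac\pi2$. Assume inductively that $\theta_{j-1}\to\theta_{j-1}^\infty$ modulo $2\pi$ and that $\lambda_{j-1}/\ell_{j-1}\to1$. For large $t_1$, the function $y=\tilde\theta_j-\theta_j^\infty$ satisfies
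\begin{equation}\label{phase}
\frac{dy}{d\tau_j}=\frac{n-2}2\sin y+O(\eta),\qquad \frac{d\log\tilde\lambda_j}{d\tau_j}=-\cos y+O(\eta).
\end{equation}
Suppose that $y$ is ever at distance more than $C\eta$ from $2\pi\mathbb Z$, with $C$ large. As $\tau_j\to\infty$, it then enters a $C\eta$-neighborhood of $\pi+2\pi\mathbb Z$ and stays there. This gives $\lambda_j\to\infty$, which is false. Since $\eta$ is arbitrary, $\theta_j\to\theta_j^\infty$ modulo $2\pi$.

Now \eqref{scale} and \eqref{model} give $(\tilde\lambda_j^{-\nu})'=(1+O(\eta))(\ell_j^{-\nu})'$ for large $t$. Integrating, and then letting $\eta\to0$, we obtain $\lambda_j/\ell_j\to1$. This completes the induction and proves \eqref{asymp}.
\end{proof}

\subsection{Existence}

As in \cite{J}, we solve backward from large times and select the data by a topological argument. The symmetry $u(t)\mapsto\bar u(-t)$ preserves the conditions \eqref{decomp}. Therefore $b_j^-=\la w_j,\bar\varphi_3\ra$ satisfies
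\begin{equation}\label{bminus}
\partial_{s_j}b_j^-=-\kappa b_j^-+O(\lambda_jE).
\end{equation}
For the same reason, Proposition~\ref{prop:rho} holds with $t_0,t_1$ interchanged and $b_j^-$ in place of $b_j$. We call this its reversed form.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Fix constants $0<\eps\ll\eps_2\ll\dots\ll\eps_J\ll1$. Let $\eps_1=0$ and $\delta=\eps^{1/2}$. Choose a Schwartz function $r_0$ with $\|u_+-r_0\|_{\Hd}\le\eps$. Then choose $T_0\ge1$ so large that $\ell_j/\ell_{j-1}\le\eps^2$ on $[T_0,\infty)$, and that the right side of \eqref{forcing} has integral at most $\eps^4$ there. Let $\theta_j^\infty=\theta_\infty-(j-1)\frac\pi2$.

For large $T_1$, and parameters in the box $|\beta_j|\le2\eps$ $(1\le j\le J)$, $|\omega_j|\le2\eps_j$ $(2\le j\le J)$, with $\omega_1=0$, let $u$ be the solution with
$$
u(T_1)=\sum_{j=1}^JS_{(e^{\omega_j}\ell_j(T_1),\,\theta_j^\infty)}(W+\beta_j\bar e_3)+e^{iT_1\Delta}u_+.
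$$
As $T_1\to\infty$, the scales separate and free waves tend to zero in $L^{2^*}$. Also $\la\bar e_3,\varphi_1\ra=\la\bar e_3,\varphi_2\ra=0$. Hence, up to errors that vanish as $T_1\to\infty$, the parameters in \eqref{decomp} at time $T_1$ are the prescribed ones, $b_j^-(T_1)=\beta_j$, and
\begin{equation}\label{final}
g(T_1)=e^{iT_1\Delta}(u_+-r_0)+\sum_j\beta_jS_j\bar e_3.
\end{equation}

\emph{Step 1: selection of the data.} Let $x_j(t)=\log(\lambda_j(t)/\ell_j(t))$. Let $q$ range over the $2J-1$ functions $b_j^-/\eps$ $(j\ge1)$ and $x_j/\eps_j$ $(j\ge2)$. Call $t\in[T_0,T_1]$ \emph{good} if $u$ exists on $[t,T_1]$, and $d_J(v)<\delta$ and $|q|<3$ for every $q$ throughout that interval.

On such an interval Corollary~\ref{cor:apriori} and Proposition~\ref{prop:ode} apply. They give $x_1=o(1)$, and so $\mu_j\les\eps^2$. Lemma~\ref{lem:mono}, the reversed Proposition~\ref{prop:rho} and \eqref{str} then give
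\begin{equation}\label{good}
\|\rho\|_{L^2}+\|g\|_{L^\infty\Hd}\les\eps,\qquad \|E\|_{L^2}=o(1)\eps.
\end{equation}
In particular $d_J(v)\les\eps\ll\delta$, and the solution can be continued. So either $T_0$ is good, or some $|q|$ reaches $3$ at the infimum of the good times.

We claim that if $|q(t')|>1$ at a good time $t'$, then $q$ has the same sign at all earlier good times $t$. For $b_j^-$ this follows from \eqref{bminus} and \eqref{good}, since
$$
b_j^-(t)=e^{\kappa(s_j(t')-s_j(t))}\big(b_j^-(t')+O(\|E\|_{L^2})\big).
$$
For $x_j$, first note that $y=0$ is attracting in backward time for the first equation in \eqref{phase}. By induction on $j$, we get $\theta_j=\theta_j^\infty+o(1)$ at all good times. Then \eqref{scale} and \eqref{model} give
$$
\big|(\tilde\lambda_j^{-\nu}-\ell_j^{-\nu})'\big|\les(o(1)+\eps_{j-1})(\ell_j^{-\nu})'.
$$
If $|x_j(t')|>\eps_j$, then $\tilde\lambda_j^{-\nu}-\ell_j^{-\nu}$ keeps its sign for $t\le t'$, and its modulus is $\gtrsim\eps_j\ell_j^{-\nu}(t')\ge\eps_j\ell_j^{-\nu}(t)$. This proves the claim.

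Let $U_q^\pm$ be the set of parameters for which $\pm q>1$ at some good time. These sets are relatively open in the box, by continuous dependence. By the claim $U_q^+\cap U_q^-=\emptyset$. They contain the two opposite faces associated with $q$. The continuous functions
$$
\operatorname{dist}\big(\cdot,(U_q^+)^c\big)-\operatorname{dist}\big(\cdot,(U_q^-)^c\big)
$$
therefore have a common zero, by the Poincar\'e--Miranda theorem. This point lies in no $U_q^\pm$. For the corresponding solution, $T_0$ is good.

\emph{Step 2: uniform tails.} Take $T_1=T_k\to\infty$, and let $u_k$ be the solutions just found. Call a quantity \emph{negligible} if its modulus tends to zero under $\lim_{T\to\infty}\limsup_{k\to\infty}$. The integrals of $D$, $\|\fe\|_Y^2$ and $\|\fe\|_{\Hd}$ over $[T,T_k]$ are negligible. Let
$$
M=\lim_{T\to\infty}\limsup_{k\to\infty}\|\rho\|_{L^2(T,T_k)}\les\eps.
$$
Integrating \eqref{bminus} forward from $T$ shows that on $[2T,T_k]$,
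$$
|b_j^-|\le o(1)\|\rho\|_{L^2(T,T_k)}+\text{negligible}.
$$
The same bound holds for $\beta_j$. By \eqref{final} and the reversed Proposition~\ref{prop:rho} on $[2T,T_k]$, we get $M\le o(1)M$, so $M=0$. Thus $\beta_j$ and $m([T,T_k])$ are negligible. By \eqref{str}, \eqref{final} and Proposition~\ref{prop:ode}, so is
\begin{equation}\label{tail}
\sup_{[T,T_k]}\Big(\Big\|u_k-\sum_jQ_j-e^{it\Delta}u_+\Big\|_{\Hd}+|\lambda_1-c_1|+|\theta_1-\theta_\infty|\Big).
\end{equation}

\emph{Step 3: the limit.} On compact subintervals of $[T_0,\infty)$, the parameters $(\log\lambda_j,\theta_j)$ of $u_k$ are bounded in $H^1_t$. Also $u_k$ is bounded in $L^\infty\Hd\cap L^2X$, and $\partial_tu_k$ is bounded in $L^\infty\dot H^{-1}$. Along a subsequence the parameters converge locally uniformly, and $u_k(t)\rightharpoonup u(t)$ in $\Hd$ for every $t\ge T_0$.

By Rellich's theorem, $u$ solves \eqref{NLS} in distributions. Since $\|f(u)\|_Y\les\|u\|_{\Hd}^{p-1}\|u\|_X$, \eqref{str} shows that it is a strong solution. By \eqref{tail} and weak lower semicontinuity, $u-\sum Q_j-e^{it\Delta}u_+\to0$ in $\Hd$, with $\mu_j\to0$ and $(\lambda_1,\theta_1)\to(c_1,\theta_\infty)$.

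Theorem~\ref{thm:main} now gives an expansion of the form \eqref{asymp}. Its data are the prescribed ones, because they are determined by the weak limits $u(t)\rightharpoonup e^{i\theta_\infty}W_{c_1}$ and $e^{-it\Delta}u(t)\rightharpoonup u_+$.
\end{proof}

\section{Spectral characterization and interaction estimates}\label{sec:spec}

We first prove the two facts about the complexified operator $\cA$ that were used in Lemma~\ref{lem:inj}. The first is well known.

\begin{lemma}\label{lem:index}
The kernel of $L$ in radial $\Hd$ is spanned by $e_1,e_2$. A finite dimensional $\cA$-invariant subspace of radial $H^2$ on which $\cA$ has spectrum in $\{\re z>0\}$ has dimension at most one.
\end{lemma}

\begin{proof}
Stereographic projection diagonalizes the problem $-\Delta\phi=\gamma V\phi$ in $\Hd$, see \cite{BE}. Its two lowest radial eigenvalues are $1$ and $p$. They are simple, with eigenfunctions $W$ and $\Lambda W$. This gives the kernel. It also shows that the Hermitian form $(Lh,h)$ is non-negative on $\{\int h_1W^p=0\}$, and vanishes there only on the kernel.

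On a subspace as in the statement, the form is invariant under $e^{s\cA}$ and tends to zero as $s\to-\infty$. So it vanishes identically. If the dimension were at least two, the subspace would contain a non-zero $h$ with $\int h_1W^p=0$. Then $\cA h=0$, a contradiction.
\end{proof}

The absence of non-zero embedded eigenvalues was recently proved by T.~Kim \cite{Kim2} for all $n\ge3$; see \cite{CGP} for one dimensional ground states. We include a short sign argument for the radial case.

\begin{lemma}\label{lem:emb}
If $\tau>0$, $h\in H^2$ is radial and $\cA h=i\tau h$, then $h=0$.
\end{lemma}

\begin{proof}
Write $h_1=Wa$ and $ih_2=Wb$. These are smooth and solve the real system $L_+(Wa)=-\tau Wb$, $L_-(Wb)=-\tau Wa$. After multiplication by $|x|^{\frac{n-1}2}$, this is an $O(|x|^{-2})$ perturbation of a constant coefficient system with exponents $\pm\sqrt\tau,\pm i\sqrt\tau$. By Levinson's theorem, the solutions that are square integrable at infinity form a line. If $h\ne0$, we may thus assume that $a$ and $b$ are real, are positive for large $|x|$, and decay exponentially with their derivatives.

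Let $y=\frac{|x|^2-n(n-2)}{|x|^2+n(n-2)}\in(-1,1)$. The operator $\mathcal D=(1-y^2)\partial_y^2-ny\partial_y$ is symmetric for the measure $d\varsigma=(1-y^2)^{\frac n2-1}dy$, and the system becomes
$$
(\mathcal D+n)a=\omega b,\qquad \mathcal Db=\omega a,\qquad \omega=\frac{\tau n(n-2)}{(1-y)^2}.
$$
For $y_1\in(-1,1)$, let $\Gamma$ solve $(\mathcal D+n)\Gamma=\omega$ with $\Gamma(y_1)=\Gamma'(y_1)=0$. Then $\Gamma''(y_1)>0$, and differentiating the equation gives
$$
\big((1-y^2)^{\frac n2+1}\Gamma''\big)'=(1-y^2)^{\frac n2}\omega'>0.
$$
So $\Gamma$ is convex and positive on $(y_1,1)$, and grows at most like a power of $(1-y)^{-1}$. The same identity shows that $\Gamma\ge c>0$ on $[\frac12,1)$, uniformly for $y_1\le0$. Integrating by parts,
\begin{equation}\label{sign}
-(1-y_1^2)^{\frac n2}b'(y_1)=\int_{y_1}^1\omega a\,d\varsigma=\int_{y_1}^1a\,(\mathcal D+n)\Gamma\,d\varsigma=\int_{y_1}^1\Gamma\omega b\,d\varsigma.
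\end{equation}
Thus $b'(y_1)<0$ whenever $b>0$ on $(y_1,1)$. It follows that $b>0$ on all of $(-1,1)$. As $y_1\to-1$, the right side of \eqref{sign} is then bounded below by a positive constant. The left side tends to zero, because $h$ is smooth at the origin. This is a contradiction.
\end{proof}

We finish with the spatial estimates of Section~\ref{sec:mod}. They use the bounds $|Q_k|\les\min(\lambda_k^{-\frac{n-2}2},\lambda_k^{\frac{n-2}2}|x|^{2-n})$ and $|\nabla Q_k|\les|Q_k|/|x|$.

\begin{proof}[Proof of Lemma~\ref{lem:N}]
Write $|h|_1=|\nabla h|+|h|/|x|$. Since $1<p<2$, homogeneity gives, for complex numbers $Q\neq0$ and $h$,
\begin{equation}\label{fprime}
\begin{gathered}
|f'(Q+h)-f'(Q)|\les\min\big(|Q|^{p-2}|h|,|h|^{p-1}\big),\\
|f'(Q+h)-f'(Q)-f''(Q)h|\les|h|^p/|Q|.
\end{gathered}
\end{equation}
Hence $|f(Q_j+h)-f(Q_j)-f'(Q_j)h|_1\les|h|^{p-1}|h|_1$.

Let $\Omega_j=\{\lambda_j\lambda_{j+1}\le|x|^2\le\lambda_j\lambda_{j-1}\}$, with $\lambda_0=\infty$ and $\lambda_{J+1}=0$. On $\Omega_j$ the function $P=\sum_{k\ne j}|Q_k|$ satisfies $P\les|Q_j|$, and $\|P\|_{L^{2^*}(\Omega_j)}=o(1)$. Take $h=g+\sum_{k\ne j}Q_k$ and use $|g|^{p-1}P\le|g|^p+P^p$. This gives
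$$
|\cN|_1\les(|g|+P)^{p-1}|g|_1+|x|^{-1}|Q_j|^{p-1}P\qquad\text{on }\Omega_j.
$$
By \eqref{hardy}, the first term is $o(1)\rho$ in $L^{2_*,2}(\Omega_j)$. The norm of the second is $O\big(\||Q_j|^{p-1}P\|_{L^2(\Omega_j)}\big)$. After rescaling,
\begin{align*}
\lambda_j^2\big\||Q_j|^{p-1}P\big\|_{L^2(\Omega_j)}^2&\les\zeta_j^2\int_0^{\mu_j^{-1/2}}\la y\ra^{n-9}\,dy+\zeta_{j+1}^2\int_{\mu_{j+1}^{1/2}}^\infty y^{3-n}\,dy\\
&\les\zeta_j^2\mu_j^{-\frac{n-7}2}+\zeta_{j+1}\mu_{j+1}=\zeta_j\mu_j^{5/2}+\zeta_{j+1}\mu_{j+1}\les\lambda_j^2D,
\end{align*}
where the terms with $\zeta_1$ or $\zeta_{J+1}$ are omitted. Sum over $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:int}]
By symmetry we may take $\sigma_j=(1,0)$ at the time considered, so that $Q_j=W$. With $Q=\sum_kQ_k$ we have
$$
\fr_j=i\Big[f(Q)-\sum_kf(Q_k)\Big]+i\big[f(Q+g)-f(Q)-f'(W)g\big]-\sum_{k\ne j}\partial_tQ_k+\fe.
$$
Call a term an error if it is $o(1)\zeta_j+O(\xi_j^2)$. By \eqref{zetaxi}, $\zeta_{j+1}$ is an error. For $k\ne j$ let $\mu=\min(\lambda_k,1/\lambda_k)$. Then $\mu^{(n-1)/2}$ is an error, whether $k<j$ or $k>j$. Put $\Pi(a,b)=\min(|a|^{p-1}|b|,|a||b|^{p-1})$. We treat the four terms in reverse order.

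Since $n\ge7$, we have $W\in L^{2_*}$. Therefore $|\la\fe,\varphi\ra|\les\|\fe\|_{\Hd}\le\xi_j^2$.

By Lemma~\ref{lem:mod}, $|\partial_tQ_k|\les\xi_j\lambda_k^{-1}|Q_k|$. Moreover $\lambda_k^{-1}\int|Q_k|W\les\mu^{\frac{n-4}2}$. So the third term contributes $O(\xi_j^2+\mu^{n-4})$. This is an error, because $n-4\ge\frac{n-1}2$.

By \eqref{fprime}, the second term contributes at most a multiple of
$$
\int V|g|^2+\sum_{k\ne j}\int|g|\,\Pi(W,Q_k)\les\xi_j^2+\sum_{k\ne j}\int|x|^4\,\Pi(W,Q_k)^2.
$$
If $k<j$, then $\Pi(W,Q_k)\les\min\big(\mu^{\frac{n-2}2}\la x\ra^{-4},\mu^2\la x\ra^{2-n}\la\mu x\ra^{-4}\big)$. Hence
$$
\int|x|^4\,\Pi(W,Q_k)^2\les\mu^{n-2}\int_0^{\mu^{-1/2}}y^{n-5}\,dy+\mu^4\int_{\mu^{-1/2}}^\infty y^{7-n}\la\mu y\ra^{-8}\,dy\les\mu^{\frac{n-1}2}.
$$
If $k>j$, rescaling by $\lambda_k$ reduces the integral to the previous one, with an extra factor $\mu^2$. So this term is an error too.

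For the first term we use $|f(a+b)-f(a)-f(b)|\les\Pi(a,b)$ repeatedly. It shows that $f(Q)-\sum f(Q_k)$ equals
$$
\Psi=f(W+Q_{j-1})-f(W)-f(Q_{j-1})\qquad(\Psi=0\text{ if }j=1),
$$
up to terms $O(\Pi(Q_k,Q_l))$ with $k<l$ and $(k,l)\ne(j-1,j)$. The integral $\int|Q_l|^{p-1}|x|^{2-n}dx$ is finite and independent of $\lambda_l$, and $|Q_l|^{p-1}\les\lambda_l^2|x|^{-4}$. Therefore
$$
\int\Pi(Q_k,Q_l)W\les\begin{cases}\|Q_k\|_\infty\int|Q_l|^{p-1}|x|^{2-n}\les\zeta_j\zeta_{j-1},&k\le j-2,\\[2pt] \zeta_j\lambda_l^2\int|x|^{-4}W\les\zeta_j\mu_{j+1}^2,&k=j-1,\ l>j,\\[2pt] \zeta_{j+1}\int|Q_k|^{p-1}|x|^{2-n}\les\zeta_{j+1},&k\ge j.\end{cases}
$$
All of these are errors.

Finally, for $j\ge2$ we have $Q_{j-1}=\zeta_je^{-i\vartheta_j}W(\mu_jx)$. So $|\Psi|\les\zeta_jV$, and $\Psi/\zeta_j-f'(W)e^{-i\vartheta_j}\to0$ pointwise as $\mu_j\to0$, uniformly in $\vartheta_j$. Since $VW\in L^1$, dominated convergence gives $\la i\Psi,\varphi\ra=\zeta_j\la if'(W)e^{-i\vartheta_j},\varphi\ra+o(1)\zeta_j$. As $if'(W)e^{-i\vartheta}=V(\sin\vartheta+ip\cos\vartheta)$, the lemma follows.
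\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975).

\bibitem{Bec} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011).

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).

\bibitem{CGP} C. Collot, P. Germain and E. Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, arXiv:2503.02957.

\bibitem{dPMW} M. del Pino, M. Musso and J. Wei, \emph{Existence and stability of infinite time bubble towers in the energy critical heat equation}, Anal. PDE 14 (2021).

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).

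\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).

\bibitem{Fos} D. Foschi, \emph{Inhomogeneous Strichartz estimates}, J. Hyperbolic Differ. Equ. 2 (2005).

\bibitem{GGodd} M. Goldberg and W. R. Green, \emph{Dispersive estimates for higher dimensional Schr\"odinger operators with threshold eigenvalues I: The odd dimensional case}, J. Funct. Anal. 269 (2015).

\bibitem{GGeven} M. Goldberg and W. R. Green, \emph{Dispersive estimates for higher dimensional Schr\"odinger operators with threshold eigenvalues II: The even dimensional case}, J. Spectr. Theory 7 (2017).

\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).

\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for the energy-critical NLS}, Anal. PDE 10 (2017).

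\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).

\bibitem{JLX} J. Jendrej, X. Li and G. Xu, \emph{Construction of two-bubble solutions for the energy-critical NLS in dimension 6}, arXiv:2608.16186.

\bibitem{Jen} A. Jensen, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions. Results in $L^2(\R^m)$, $m\ge5$}, Duke Math. J. 47 (1980).

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).

\bibitem{KV} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).

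\bibitem{KiM} K. Kim and F. Merle, \emph{On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation}, Comm. Pure Appl. Math. 78 (2025).

\bibitem{Kim1} T. Kim, \emph{Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.26127.

\bibitem{Kim2} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

\bibitem{LZ} D. Li and X. Zhang, \emph{Dynamics for the energy critical nonlinear Schr\"odinger equation in high dimensions}, J. Funct. Anal. 256 (2009).

\bibitem{OP} C. Ortoleva and G. Perelman, \emph{Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$}, Algebra i Analiz 25 (2013).

\bibitem{Sch} T. Schmid, \emph{Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation}, arXiv:2308.01883.

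\bibitem{Vil} M. C. Vilela, \emph{Inhomogeneous Strichartz estimates for the Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{Yin} Y. Yin, \emph{Construction of infinite time bubble tower solutions for energy critical equivariant Schr\"odinger maps}, arXiv:2610.05075.

\end{thebibliography}

\end{document}
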